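# Full-plane non-coexistence without FKG

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klausen and Kravitz proved that, for translation-invariant, ergodic, finite-energy bond percolation on $\mathbb Z^2$, infinite primal and dual clusters cannot coexist in a half-plane. They asked whether the same holds in the full plane when the measure is finitely dependent. We prove that it does, in a stronger form: if there is an infinite cluster, then dual connection probabilities decay exponentially. We assume no positive association and no reflection or rotation symmetry. It follows that self-dual measures in this class do not percolate and that the percolation probability is continuous. We also prove that the uniform odd subgraph of $\mathbb Z^2$ has no infinite cluster, which was previously known only in the half-plane. The main tool is a square-root trick that does not use the FKG inequality.

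## 1. Introduction

Let $\mu$ be the law of a bond configuration $\omega\in\{0,1\}^{E(\mathbb Z^2)}$. The dual configuration $\omega^*$ consists of the dual edges that cross closed edges. Distances and $|\cdot|$ refer to the supremum norm unless stated otherwise.

- $\mu$ is *$k$-dependent* if the restrictions of $\omega$ to any two edge sets at distance at least $k$ are independent. It is *finitely dependent* if this holds for some $k\ge1$. A translation-invariant, finitely dependent measure is ergodic.
- $\mu$ has *finite energy* if there is $\delta>0$ such that $\delta\le\mu(\omega_e=1\mid \omega_f,\ f\neq e)\le1-\delta$ almost surely, for every edge $e$. This is the definition used in [KK].
- A configuration has *exponential decay* if there are $C,c>0$ such that a given vertex is connected to distance $n$ with probability at most $Ce^{-cn}$.

### Previous results

For positively associated (FKG) measures, non-coexistence of infinite primal and dual clusters is classical. See Harris [Ha], Gandolfi–Keane–Russo [GKR], Zhang's argument in [Gr], and, without lattice symmetries, Sheffield [Sh, Theorem 9.3.1] and [DRT]. Baldasso's recent criterion [Ba] for absence of percolation at criticality in dependent planar models assumes FKG and all lattice symmetries.

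Without FKG, Beffara and Gayet [BG] proved box-crossing estimates for certain models close to a product measure. Muirhead, Rivera and Vanneuville [MRV] located the phase transition for planar Gaussian fields, by a sprinkling method that does not decide what happens at the critical level. The best general non-coexistence result is the following.

**Theorem (Klausen–Kravitz [KK, Theorem 1.1]).** *Let $\mu$ be translation-invariant, ergodic and of finite energy. Restrict $\omega$ and $\omega^*$ to the upper half-plane. Then one of three alternatives holds almost surely: the first restriction has a unique infinite cluster and the second has none; the reverse; or neither has one.*

In [KK, Theorem 1.2], finite energy is weakened to having finitely many infinite clusters. Timár [Ti] extended half-plane non-coexistence to parabolic unimodular planar maps.

In the full plane a further hypothesis is needed. Häggström and Mester [HM] constructed a translation-invariant, finite-energy site percolation in which infinite open and closed clusters coexist. Klausen and Kravitz [KK, Question 5.1] asked whether their trichotomy holds in the full plane under finite dependence.

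### New results

We answer this question positively, with a stronger conclusion.

**Theorem 1.** *Let $\mu$ be a translation-invariant, finitely dependent, finite-energy bond percolation on $\mathbb Z^2$. Then exactly one of the following holds in the full plane.*

1. *Almost surely $\omega$ has a unique infinite cluster, and $\omega^*$ has exponential decay.*
2. *Almost surely $\omega^*$ has a unique infinite cluster, and $\omega$ has exponential decay.*
3. *Almost surely neither $\omega$ nor $\omega^*$ has an infinite cluster.*

*In case 1, almost surely every sector of positive angle contains an infinite path of $\omega$. In case 2 the same holds for $\omega^*$.*

In particular, for these measures, percolation in the plane is equivalent to percolation in a half-plane. Write $\theta(\mu)=\mu(0\leftrightarrow\infty)$.

**Corollary 2.**

(a) *If $\mu$ is as in Theorem 1 and is self-dual, then $\theta(\mu)=0$.*

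(b) *For each $k$, the function $\theta$ is weakly continuous on the set of translation-invariant, $k$-dependent, finite-energy measures. So in any continuous family of such measures, the set of percolating parameters is open.*

(c) *In a translation-invariant, finitely dependent, finite-energy site percolation on $\mathbb Z^2$, an infinite open cluster and an infinite closed $*$-cluster (diagonal steps allowed) almost surely do not coexist.*

The method also applies to a model without finite energy. Whether the uniform odd subgraph of $\mathbb Z^2$ percolates was asked by Hansen and Klausen [HK]. Klausen and Kravitz [KK, Theorem 4.2] showed that it does not percolate in the half-plane.

**Theorem 3.** *The uniform odd subgraph of $\mathbb Z^2$ almost surely has no infinite cluster.*

Finite energy cannot be dropped from Theorem 1, because of the random walk web [KK, Example 5.2]. Finite dependence cannot be dropped from Corollary 2(c), because of [HM]. Our results do not cover measures with unbounded range of dependence, to which the half-plane theorem still applies.

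### Method

Section 3 proves a square-root trick for connections from a box to the arcs of a larger box. We explore the clusters of the arcs one after another, each time using only edges independent of those already seen. A parity argument shows that the gaps between the explored regions leave only a bounded number of open edges. These can then be blocked at bounded cost. Exploring a region and using independence beyond it goes back to Harris [Ha].

Section 4 deduces a finite-size criterion. Lemma 8 adapts the landing-interval construction and the choice of scales of Duminil-Copin, Sidoravicius and Tassion [DST]; see also [Ta]. Without symmetry, this gives likely connections in only one uncontrolled direction. An amplification argument then gives both coordinate directions.

## 2. Notation and a general theorem

Let $\Lambda_n(x)=\{y\in\mathbb Z^2:|y-x|\le n\}$ and $\partial\Lambda_n(x)=\{y:|y-x|=n\}$, and write $\Lambda_n=\Lambda_n(0)$. An *arc* is a set of consecutive vertices of the cycle $\partial\Lambda_n$.

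For $A\subset\mathbb Z^2$, let $E(A)$ be the set of edges with both endpoints in $A$. Let $\Delta A$ be the set of edges with exactly one endpoint in $A$. Put $\mathcal F_A=\sigma(\omega_e:e\notin E(A))$. A vertex set is *connected* if it is connected in the lattice, regardless of $\omega$. We identify dual vertices with faces.

Besides elementary planar duality, we use two known results.

**(BK1)** A translation-invariant, finite-energy bond or site percolation on $\mathbb Z^2$ almost surely has at most one infinite cluster [BK].

**(BK2)** In any translation-invariant bond percolation on $\mathbb Z^2$, almost surely no cluster has three or more ends [LP, Exercise 7.24].

A *domain* is a finite set $A\subset\mathbb Z^2$ such that $A$ and $\mathbb Z^2\setminus A$ are both connected. A *leak* of $A$ is an open edge of $\Delta A$. The set of leaks is $\mathcal F_A$-measurable.

**Definition.** The measure $\mu$ is *sealable* if for every integer $M\ge0$ there are an integer $a(M)\ge0$ and a number $c(M)>0$ with the following property. For every $s\ge0$ and every domain $A\supseteq\Lambda_{s+a(M)}$,
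$$\mu(\Lambda_s\not\leftrightarrow\infty\mid\mathcal F_A)\ge c(M)$$
almost surely on the event that $A$ has at most $M$ leaks.

Finite energy implies sealability, with $a(M)=1$ and $c(M)=\delta^{3M}$. Indeed, let $Y$ be the set of endpoints in $A$ of the leaks. Then $Y\cap\Lambda_s=\emptyset$, and at most $3M$ edges of $E(A)$ meet $Y$. If these edges are closed, then $\Lambda_s\not\leftrightarrow\infty$.

Let $\mathrm{Circ}_w$ be the event that $\Lambda_{6w}\setminus\Lambda_w$ contains an open circuit surrounding $\Lambda_w$. All our results follow from the next theorem.

**Theorem 4.** *Let $\mu$ be translation-invariant, $k$-dependent and sealable. Suppose that $\omega$ almost surely has exactly one infinite cluster. Then*
$$\sup_{w\ge k}\mu(\mathrm{Circ}_w)=1.\tag{1}$$
*Moreover, $\omega^*$ has exponential decay, and almost surely every sector of positive angle contains an infinite open path.*

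## 3. A square-root trick without FKG

**Proposition 5.** *Let $\mu$ be $k$-dependent and sealable. For every $m\ge1$ there are $b\in\mathbb N$ and $c>0$ such that, for all $n>r\ge b$ and every partition of $\partial\Lambda_n$ into nonempty arcs $I_1,\dots,I_m$,*
$$\mu(\Lambda_{r-b}\not\leftrightarrow\infty)\ \ge\ c\prod_{i=1}^m\mu(\Lambda_r\not\leftrightarrow I_i\text{ in }\Lambda_n).$$

The point is that $b$ and $c$ depend on neither $r$ nor $n$.

In this section, write $\Lambda=\Lambda_n$ and $K=2k+4$. The plane graph $\Lambda$ has unit squares as *inner faces*, and one *outer face*.

For $B\subseteq\Lambda$ and an inner face $f$, let $d_B(f)$ be the length of a shortest dual path, through inner faces, from $f$ to an inner face with a corner in $B$. Put $d_\emptyset=\infty$. Call an edge of $E(\Lambda)$ *$B$-fresh* if every inner face $f$ that it borders has $d_B(f)\ge K$.

A $B$-fresh edge is at distance at least $K/2-1=k+1$ from $B$. Hence the $B$-fresh edges are independent of the edges with an endpoint in $B$.

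The following lemma is deterministic.

**Lemma 6.** *Let $K+1\le\rho<n$. Let $B,C\subseteq\Lambda\setminus\Lambda_\rho$ be connected, with $B$ possibly empty and $C$ nonempty. There is a set $F=F(B,C,\rho)\subseteq E(\Lambda)$ such that:*

(i) *every lattice path in $\Lambda\setminus B$ from $0$ to $C\cap\partial\Lambda$ uses an edge of $F$;*

(ii) *every $B$-fresh edge of $F$ lies in $\Delta C$, and at most $2K+2$ edges of $F$ are not $B$-fresh;*

(iii) *$F\cap E(\Lambda_{\rho-K-1})=\emptyset$.*

*Proof.* Call the paths in (i) *test paths*. If there are none, take $F=\emptyset$.

Let $U$ be the component of $0$ in $\Lambda\setminus C$. Both $U$ and $\Lambda\setminus U$ are connected. So the edges of $\Lambda$ between them form a minimal cut, and their duals form a cycle $\gamma$ in the plane dual of $\Lambda$. This cycle may pass once through the outer face. It crosses only edges of $\Delta C$, and it crosses each test path an odd number of times.

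*Cutting $\gamma$ into pieces.* Mark the inner faces $f$ of $\gamma$ with $d_B(f)\le K$. If none is marked, let $F$ be the set of edges crossed by $\gamma$. These are all fresh, and (i)–(iii) hold.

Otherwise, the marked faces cut $\gamma$ into segments. For each marked face $f$, fix a dual path $g_f$ realising $d_B(f)$. Extend the segment from $f$ to $f'$ by $g_f$ at one end and by $g_{f'}$ at the other, and call the resulting dual walk a *piece*. Each $g_f$ is used twice. Therefore the total number of crossings of any test path by all the pieces is odd.

At most one piece visits the outer face. Call the other pieces *ordinary*.

*An ordinary piece crosses all test paths with the same parity.* Let $\pi,\pi'$ be test paths. Join their endpoints on $\partial\Lambda$ through the outer face, to obtain a closed curve $\kappa$. Both ends of an ordinary piece are faces with a corner in $B$. Since $B$ is connected, we can close the piece by going to these corners and following a lattice path in $B$. The added part does not meet $\kappa$. Two closed plane curves that meet transversally cross an even number of times. So the piece crosses $\pi$ and $\pi'$ with the same parity.

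*Choice of $F$.* If some ordinary piece has odd parity, choose it. If not, the piece through the outer face exists and crosses every test path an odd number of times; choose that one. Let $F$ be the set of edges crossed by the chosen piece. Then (i) holds.

The two paths $g_f,g_{f'}$ cross at most $2K$ edges, none of them fresh. Every other edge of $F$ is crossed by the segment, and so lies in $\Delta C$. A step between two inner faces, at least one of them unmarked, crosses a fresh edge, because $d_B$ changes by at most one in a step. So the segment either has a single step, or crosses non-fresh edges only when entering and leaving the outer face. This proves (ii).

Edges of $\Delta C$ are not in $E(\Lambda_\rho)$. The edges crossed by $g_f$ and $g_{f'}$ have their endpoints within distance $K+1$ of $B$. This proves (iii). ∎

*Proof of Proposition 5.* Number the arcs in cyclic order, and put
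$$q_i=\mu(\Lambda_r\not\leftrightarrow I_i\text{ in }\Lambda),\qquad r_i=r-i(K+1),$$
$$M=m(2K+2),\qquad b=m(K+1)+a(M).$$

We define a procedure with $m$ steps, which may abort. It starts from $B_0=\emptyset$. If it survives step $i$, it produces a set $B_i\subseteq\Lambda$ with these properties.

(P1) $B_i$ is connected, contains $I_1\cup\dots\cup I_i$, and is disjoint from $\Lambda_{r_i}$.

(P2) At most $i(2K+2)$ edges of $E(\Lambda)\cap\Delta B_i$ are open.

(P3) For each fixed $B$, the event $\{B_i=B\}$, which includes survival, depends only on the edges of $E(\Lambda)$ with an endpoint in $B$.

*Step $i$.* Suppose $B_{i-1}=B$. Let $C$ consist of $I_i$ and all vertices joined to $I_i$ by a path of open $B$-fresh edges. Then $C$ is connected, and every $B$-fresh edge of $\Delta C$ is closed. Abort if $C$ meets $\Lambda_r$.

For fixed $B$, the event $\{C\cap\Lambda_r=\emptyset\}$ depends only on $B$-fresh edges. By (P3) it is independent of $\{B_{i-1}=B\}$. It also contains $\{\Lambda_r\not\leftrightarrow I_i\text{ in }\Lambda\}$. Hence
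$$\mu(\text{the procedure survives step }i\mid B_{i-1}=B)\ge q_i.\tag{2}$$

Suppose it survives, and let $F=F(B,C,r_{i-1})$. Let $D$ be the set of vertices reachable from $0$ by lattice paths in $\Lambda\setminus B$ that avoid $F$. By (iii), $D\supseteq\Lambda_{r_i}$.

We claim that $D\cap C=\emptyset$. A vertex of $C\setminus B$ is joined to $I_i$ by a path of fresh edges inside $C$, possibly of length zero. This path avoids $B$, and by (ii) it avoids $F$. If the vertex were in $D$, we would contradict (i).

The set $B\cup C$ is connected, since consecutive arcs are adjacent. Define $B_i$ to be the component of $\Lambda\setminus D$ containing $B\cup C$. Then (P1) holds.

An edge of $E(\Lambda)\cap\Delta B_i$ joins $B_i$ to $D$, so it lies in $\Delta B$ or in $F$. The fresh edges of $F$ are closed, so at most $2K+2$ edges of $F$ are open. This gives (P2).

Finally, $B_i$ is a deterministic function of the pair $(B,C)$, and it contains $B\cup C$. The event that the procedure produces a given pair $(B,C)$ depends only on edges with an endpoint in $B\cup C$. This gives (P3).

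*Conclusion.* By (2), the procedure survives all steps with probability at least $\prod_iq_i$. In that case put $A=\Lambda\setminus B_m$.

The set $A$ is connected, because it is the union of the last set $D$ and some components of $\Lambda\setminus D$. Its complement in $\mathbb Z^2$ is connected, because $B_m$ is connected and contains $\partial\Lambda$. So $A$ is a domain. It contains $\Lambda_{r_m}=\Lambda_{r-b+a(M)}$, and it has at most $M$ leaks.

By (P3), $\{A=A_0\}\in\mathcal F_{A_0}$ for every possible value $A_0$. Sealability therefore gives
$$\mu(\Lambda_{r-b}\not\leftrightarrow\infty,\ A=A_0)\ge c(M)\,\mu(A=A_0).$$
Sum over $A_0$. ∎

**Corollary 7.** *Assume the hypotheses of Theorem 4, and let $m\ge1$ and $\varepsilon>0$. For all sufficiently large $r$, and all $n>r$, every partition of $\partial\Lambda_n$ into at most $m$ arcs contains an arc $I$ with*
$$\mu(\Lambda_r\leftrightarrow I\text{ in }\Lambda_n)\ge1-\varepsilon.$$

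*Proof.* We have $\mu(\Lambda_s\not\leftrightarrow\infty)\to0$ as $s\to\infty$. Apply Proposition 5 for each number of arcs up to $m$. ∎

## 4. Proof of Theorem 4

### 4.1 Parameters

Fix $\eta\in(0,1/2)$. We will find $w\ge k$ with $\mu(\mathrm{Circ}_w)\ge1-32\eta$.

For an integer $\ell\ge3$, put $T=4^{\ell-2}$ and $H=4^{3\ell}$. Choose $\ell$ large, and then $\varepsilon\in(0,1/8)$ small, so that
$$\beta:=2^{-T}+30T\varepsilon\qquad\text{satisfies}\qquad 4TH\beta\le\eta.\tag{3}$$

Put $L=4^8$. Choose $r$ so that Corollary 7 holds with this $\varepsilon$ and $m=4(L+2)$, and so that $\mu(\Lambda_r\leftrightarrow\infty)>1-\varepsilon$.

For $R>r$, let $\mathcal U_x$ be the event that exactly one cluster of the restriction of $\omega$ to $\Lambda_R(x)$ meets both $\Lambda_r(x)$ and $\partial\Lambda_R(x)$. On this event, call that cluster $S_x$. Uniqueness of the infinite cluster gives $\mu(\mathcal U_0)\to\mu(\Lambda_r\leftrightarrow\infty)$ as $R\to\infty$. Fix $R>\max(r,k)$ with $\mu(\mathcal U_0)\ge1-\varepsilon$.

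For a box $V$, say that *$x\approx y$ in $V$* if all of the following hold:

- $V$ contains $\Lambda_R(x)\cup\Lambda_R(y)$;
- $\mathcal U_x$ and $\mathcal U_y$ occur;
- $S_x$ and $S_y$ are connected by open edges in $V$.

This event depends only on $E(V)$. The relation is symmetric and transitive, and it persists when $V$ is enlarged. Put
$$\varphi(u,n)=1-\mu(0\approx u\text{ in }\Lambda_n).$$
This is non-increasing in $n$, and $\varphi(u,n)<1$ forces $|u|\le n$. Translation invariance and a union bound give, for integers $h\ge1$,
$$\varphi(hu,\ n+h|u|)\le h\,\varphi(u,n).\tag{4}$$

We work at the scales $n_j=4^jR$, $j\ge1$.

### 4.2 A likely connection in some direction

Call $j$ *good* if there is $v\in\mathbb Z^2$ with
$$\tfrac34n_j\le|v|\le\tfrac54n_j\qquad\text{and}\qquad\varphi(v,2n_j)\le5\varepsilon.$$

**Lemma 8.** *At least $N/2-O(1)$ of the indices $1,\dots,N$ are good, where the error term does not depend on $N$.*

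*Proof.* Call an arc $I\subseteq\partial\Lambda_{n_j}$ *likely* if $\mu(\Lambda_r\leftrightarrow I\text{ in }\Lambda_{n_j})\ge1-\varepsilon$. The empty set is not likely.

Partition $\partial\Lambda_{n_j}$ into four sides of $2n_j$ vertices each. There is a side $\sigma_j\in\{\text{bottom},\text{right},\text{top},\text{left}\}$ such that every partition of it into at most $L+2$ intervals contains a likely interval. Otherwise we could combine four offending partitions and contradict the choice of $r$.

Identify this side with an interval of integers, using the coordinate that varies along it. The whole side is likely. Let $x_j^-$ be the least $x$ such that the part of the side with coordinate $\le x$ is likely. Let $x_j^+$ be the greatest $x$ such that the part with coordinate $\ge x$ is likely.

The parts with coordinate $<x_j^-$ and $>x_j^+$ are not likely. By the choice of $\sigma_j$, it follows that $x_j^-\le x_j^+$ and that
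$$\text{every partition of }[x_j^-,x_j^+]\text{ into at most }L\text{ intervals contains a likely one.}\tag{5}$$
Put $\alpha_j=x_j^+-x_j^-+1$, so that $1\le\alpha_j\le2n_j$.

**Claim.** *If some $i<j$ has $\sigma_i=\sigma_j$ and $\alpha_j\le L\alpha_i$, then $j$ is good.*

We describe the case of the bottom side; the other cases differ only in notation. By (5), there is a likely interval $J$ at scale $n_j$ with at most $\alpha_i$ vertices. Choose $v=(v_1,-n_j+n_i)$ such that $v_1+[x_i^-,x_i^+]\supseteq J$. Then $|v_1|\le n_j+n_i$. Since $n_i\le n_j/4$, we get $\frac34n_j\le|v|\le\frac54n_j$.

The box $V=\Lambda_{n_i}(v)$ lies in $\Lambda_{2n_j}$ and is disjoint from $\Lambda_r$. Its bottom row lies on the same line as that of $\Lambda_{n_j}$. With probability at least $1-5\varepsilon$, both $\mathcal U_0$ and $\mathcal U_v$ occur and the following three open paths exist:

- a path in $V$ from $\Lambda_r(v)$ to a bottom vertex $p$ with abscissa at most $v_1+x_i^-$;
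- a path in $V$ from $\Lambda_r(v)$ to a bottom vertex $q$ with abscissa at least $v_1+x_i^+$;
- a path in $\Lambda_{n_j}$ from $\Lambda_r$ to $J$.

The first two paths start in $S_v$. So the cluster of $S_v$ in $V$ contains a path $\tau$ from $p$ to $q$.

The third path starts in $S_0$, at a vertex outside $V$, and never goes below the bottom line. Its final portion is therefore a path in $V$ from the left, top or right side of $V$ to a bottom vertex weakly between $p$ and $q$. By planarity it meets $\tau$. Hence $0\approx v$ in $\Lambda_{2n_j}$, which proves the claim.

Now let $j_1<\dots<j_h\le N$ be indices that are not good and have the same side. By the claim, $\alpha$ grows by a factor greater than $L$ from each to the next. So $L^{h-1}\le2\cdot4^NR$, that is, $h\le N/8+O(1)$. Summing over the four sides proves the lemma. ∎

### 4.3 Amplification

A likely connection in one direction gives many independent attempts at a connection in any other.

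**Lemma 9.** *If $j$ is good and $\varphi(u,n_j)\le1/2$, then $\varphi(u,4Tn_j)\le\beta$.*

*Proof.* Write $n=n_j$, and let $v$ be as in the definition of a good index. Consider the $T$ events
$$3tv\approx3tv+u\ \text{ in }\Lambda_n(3tv),\qquad 0\le t<T.$$
Their boxes are at mutual distance at least $\frac94n-2n\ge k$, so the events are independent. At least one occurs, except with probability at most $2^{-T}$.

Consider also the events
$$iv\approx(i+1)v\ \text{ in }\Lambda_{2n}(iv),\qquad u+iv\approx u+(i+1)v\ \text{ in }\Lambda_{2n}(u+iv),$$
for $0\le i<3(T-1)$. All of them occur, except with probability at most $30T\varepsilon$.

Since $|u|\le n$ and $|v|\le\frac54n$, all these boxes lie in $\Lambda_{4Tn}$. So with probability at least $1-\beta$ there is a $t$ with
$$0\approx3tv\approx3tv+u\approx u\quad\text{in }\Lambda_{4Tn}.\qquad∎$$

**Lemma 10.** *There is $w\ge k$ such that $\varphi(we_1,2w)\le\eta$ and $\varphi(we_2,2w)\le\eta$, where $e_1,e_2$ are the coordinate vectors.*

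*Proof.* With probability at least $1-4\varepsilon>1/2$, the events $\mathcal U_0$ and $\mathcal U_{e_i}$ occur and the infinite cluster meets both $\Lambda_r$ and $\Lambda_r(e_i)$. In that case $0\approx e_i$ in all large boxes.

So for all $j$ at least some $j_0$, there is a largest integer $t_j\ge1$ with
$$\varphi(t_je_1,n_j)\le\tfrac12\qquad\text{and}\qquad\varphi(t_je_2,n_j)\le\tfrac12.$$
The sequence $(t_j)$ is non-decreasing, and $t_j\le n_j$. For good $j\ge j_0$, Lemma 9 and (4) give
$$\varphi(ht_je_i,\ 4Tn_j+ht_j)\le h\beta\qquad(h\ge1,\ i=1,2).\tag{6}$$

Suppose that $Ht_j\le n_j$ for every good $j\ge j_0$. Take $h=H$ in (6). We have $H\beta\le1/2$ by (3), and $(4T+1)n_j\le n_{j+\ell}$. Hence $t_{j+\ell}\ge Ht_j$ for every good $j\ge j_0$.

By Lemma 8, the interval $[j_0,N]$ contains at least $N/(2\ell)-O(1)$ good indices spaced at least $\ell$ apart. Therefore
$$4^{N+\ell}R\ \ge\ t_{N+\ell}\ \ge\ H^{N/(2\ell)-O(1)}=4^{3N/2-O(1)}.$$
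This is false for large $N$.

So some good $j\ge j_0$ has $Ht_j>n_j$. Put $w=4THt_j$, so that $w>4Tn_j\ge k$. Then (6) with $h=4TH$, together with (3), gives $\varphi(we_i,2w)\le\eta$. ∎

*Proof of (1).* Divide the boundary of the square $[-4w,4w]^2$ into 32 segments $[x,x+we_i]$. By Lemma 10, with probability at least $1-32\eta$ we have $x\approx x+we_i$ in $\Lambda_{2w}(x)$ for every segment.

On this event, choose a vertex $z_x\in S_x$ for each division point $x$. Join $z_x$ to $z_{x+we_i}$ by an open path in $\Lambda_{2w}(x)$. These paths form an open closed walk in $\Lambda_{6w}$.

Each square $x+[-2w,2w]^2$ is convex, contains the corresponding path and segment, and is disjoint from $[-w,w]^2$. So the walk is homotopic to the boundary of $[-4w,4w]^2$ in the complement of $[-w,w]^2$. It therefore contains a circuit surrounding $\Lambda_w$. As $\eta$ was arbitrary, (1) follows. ∎

### 4.4 Exponential decay and sectors

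The remaining steps are standard. Put $\eta_0=16^{-169}$.

**Lemma 11.** *Let $\nu$ be translation-invariant and $k$-dependent. Suppose $\nu(\mathrm{Circ}_w)\ge1-\eta_0$ for some $w\ge k$. Then for real $n>12w$, a given dual vertex is connected in $\omega^*$ to distance at least $n$ with probability at most $2^{-n/w}$.*

*Proof.* Call $x\in\mathbb Z^2$ *bad* if the translate of $\mathrm{Circ}_w$ by $wx$ fails. Take a path of $\omega^*$ from $(\frac12,\frac12)$ to distance at least $n$. For each of its vertices $z$, the site $\lfloor z/w\rfloor$ (rounded coordinatewise) is bad. Otherwise the path would be trapped inside an open circuit of diameter at most $12w$.

Hence there is a self-avoiding $*$-path of $h=\lceil n/w\rceil$ bad sites starting at $0$. There are at most $8^h$ candidates for it. Each contains at least $h/169$ sites that are congruent modulo $13\mathbb Z^2$, and such sites are bad independently. So the probability is at most $8^h\eta_0^{h/169}=2^{-h}$. ∎

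By (1) and Lemma 11, $\omega^*$ has exponential decay. By Borel–Cantelli, almost surely all but finitely many dual vertices $z$ lie in dual clusters of diameter at most $|z|^{1/4}$. Fix such a configuration.

Take any $u\in\mathbb R^2$ with $|u|=1$, and let $p_i$ be a lattice point nearest to $i^2u$. For large $i$, the rectangles
$$p_i+[-10i,10i]\times[-i,i]\qquad\text{and}\qquad p_i+[-i,i]\times[-10i,10i]$$
have no dual crossing in the short direction. So they have open crossings in the long direction.

Since $|p_{i+1}-p_i|\le2i+2$, the $i$th horizontal crossing meets the $i$th and $(i+1)$st vertical crossings. The union of these crossings contains an infinite open path with asymptotic direction $u$. Every sector with $u$ as an interior direction contains a tail of this path. This completes the proof of Theorem 4. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* The laws of $\omega$ and $\omega^*$ are both translation-invariant, finitely dependent and of finite energy. In particular they are sealable. By ergodicity and (BK1), each has almost surely no infinite cluster or almost surely exactly one. If one of them has an infinite cluster, apply Theorem 4 to it. The three cases are mutually exclusive, because exponential decay rules out an infinite cluster. ∎

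*Proof of Corollary 2.* (a) Self-duality exchanges cases 1 and 2 of Theorem 1. They are mutually exclusive, so case 3 holds.

(b) Let $\mu_j\to\mu$ weakly within the class. The function $\theta$ is the decreasing limit of the continuous functions $\nu\mapsto\nu(0\leftrightarrow\partial\Lambda_n)$. So $\limsup_j\theta(\mu_j)\le\theta(\mu)$, which settles the case $\theta(\mu)=0$.

If $\theta(\mu)>0$, Theorem 4 gives $w\ge k$ with $\mu(\mathrm{Circ}_w)>1-\eta_0$. The same inequality holds for $\mu_j$ when $j$ is large.

If the cluster of $0$ is finite and reaches $\partial\Lambda_n$, it is surrounded by a circuit of $\omega^*$. This circuit passes through $(t+\frac12,\frac12)$ for some integer $t\ge0$, and has diameter at least $\max(n,t)$. For $n>24w$ and large $j$, Lemma 11 gives
$$0\le\mu_j(0\leftrightarrow\partial\Lambda_n)-\theta(\mu_j)\le\sum_{t\ge0}2^{-\max(n,t)/(2w)}.$$
The right side tends to $0$ as $n\to\infty$ and does not depend on $j$. Hence $\theta(\mu_j)\to\theta(\mu)$.

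(c) Let $\xi$ be the site configuration, with law $\mathbb P$, and put $\omega_{xy}=\xi_x\xi_y$. This bond process is translation-invariant and finitely dependent. We check that it is sealable.

Let $A\supseteq\Lambda_{s+1}$ be a domain. Let $G\in\mathcal F_A$ be an event on which the endpoints in $A$ of the leaks form a fixed set $Y$ of size at most $M$. Let $X$ be the set of vertices of $A\setminus Y$ adjacent to $Y$. It has at most $3M$ elements. If all sites of $X$ are closed, then on $G$ we have $\Lambda_s\not\leftrightarrow\infty$.

On $G$, closing the sites of $X$ changes no edge outside $E(A)$, because no leak has an endpoint in $X$. So $G$ is contained in the event $G'$ that the configuration lies in $G$ after $X$ is closed. The event $G'$ depends only on sites outside $X$. Finite energy gives
$$\mathbb P(G\cap\{X\text{ closed}\})=\mathbb P(G'\cap\{X\text{ closed}\})\ge\delta^{3M}\,\mathbb P(G).$$
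This proves sealability.

If $\xi$ has an infinite open cluster with positive probability, then Theorem 4 applies, by ergodicity and (BK1). So $\omega^*$ has no infinite cluster, and every box is surrounded by a circuit of open sites. No closed $*$-path can cross such a circuit. ∎

## 6. The uniform odd subgraph

Fix a perfect matching $\mathcal M$ of $\mathbb Z^2$, and let $(\zeta_f)$ be independent uniform bits indexed by the faces. For an edge $e$ between faces $f$ and $f'$, put
$$\omega_e=\mathbf 1_{e\in\mathcal M}+\zeta_f+\zeta_{f'}\pmod2.$$
Every vertex has odd degree in $\omega$. In this section, $\mu$ is the law of $\omega$. This is the *uniform odd subgraph* of [KK, Section 4.1], and it is $2$-dependent.

Every even subgraph of $\mathbb Z^2$ is the mod 2 gradient of a function on the faces. So $\mu$ is invariant under adding any fixed even subgraph mod 2. It follows that $\mu$ is translation-invariant, since two perfect matchings differ by an even subgraph. It also follows that $1-\omega$ has law $\mu$, since $\mathbb Z^2$ itself is even.

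We verify the other two hypotheses of Theorem 4.

**Lemma 12.** *The uniform odd subgraph is sealable, with $a(M)=5M$ and $c(M)=2^{-7M}$.*

*Proof.* We remove the leaks one at a time. Let $A\supseteq\Lambda_\rho$ be a domain, with $\rho\ge5$. Put $B=\mathbb Z^2\setminus A$, and let $v\in A$ be adjacent to $B$. We construct domains $A_1,A_2$, depending only on $A$ and $v$, such that
$$\Lambda_{\rho-5}\subseteq A_i\subseteq A\setminus\{v\}\qquad\text{and}\qquad\max_{i=1,2}\mu(Z_i\mid\mathcal F_A)\ge2^{-7}.\tag{7}$$
Here $Z_i$ is the event that all edges of $E(A)\cap\Delta A_i$ are closed.

*Step 1: a short dual path separating $v$ from $0$.* Call a face *free* if its four corners lie in $A$. Let $d(f)$ be the dual graph distance from $f$ to the set of non-free faces. For each free face, choose a neighbouring face with smaller $d$. Following these choices gives a dual path $g_f$ of length $d(f)$ from $f$ to a non-free face. Two such paths coincide from the first face at which they meet.

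Let $W$ be the set of vertices whose four faces are free. Then $0\in W$ and $v\notin W$.

Consider an edge $e=\{x,x'\}\in\Delta W$ with $x\in W$. Its two faces $f,f'$ are free. Some face at $x'$ is not free, so $d(f),d(f')\le2$ and $|x|\ge\rho-1$. Let $P_e$ be the dual walk made of $g_f$ reversed, the step across $e$, and $g_{f'}$. It has length at most $5$ and crosses only edges of $E(A)$. The centres of its faces lie in the square
$$\Sigma_x=x+[-\tfrac52,\tfrac52]^2,$$
which does not contain $0$.

Fix a lattice path $\pi$ in $A$ from $0$ to $v$. It uses an odd number of edges of $\Delta W$. Each face borders an even number of edges of $\Delta W$, so the paths $g_f$ cancel in the mod 2 sum of all the walks $P_e$. Hence some $P=P_e$ crosses $\pi$ an odd number of times. Fix this $e$ and the corresponding $x,f,f'$.

Both ends of $P$ are faces with a corner in the connected set $B$. Closing $P$ through $B$, as in Lemma 6, shows that $P$ crosses every path in $A$ from $0$ to $v$ an odd number of times.

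The walk $P$ is self-avoiding. Otherwise $g_f$ and $g_{f'}$ would merge. Then $P$, taken mod 2, would be empty or would be the dual 4-cycle around a single vertex. An odd crossing number excludes the first case and forces that vertex to be $0$ or $v$. It is not $0$, because $0\notin\Sigma_x$. It is not $v$, because $v$ has an edge outside $E(A)$.

*Step 2: two paths with opposite parities.* Let $Q$ be the dual 4-cycle around $x$. All its faces are free, and $P$ visits at least two of them. Replace the part of $P$ between its first and last visits to $Q$ by either of the two arcs of $Q$. This gives self-avoiding dual paths $P_1,P_2$ of length at most $7$, whose interior faces are free. The sets of edges they cross differ by exactly the four edges at $x$.

The paths $P$ and $P_i$ together form a closed dual walk. It does not wind around $0$, because it lies in $\Sigma_x$. It does not wind around $v$, because $v$ is joined to infinity by edges outside $E(A)$. So $P_i$ also crosses every path in $A$ from $0$ to $v$ an odd number of times.

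Toggling the four edges of a free face preserves the conditional law of $\omega$ given $\mathcal F_A$. At an interior face of $P_i$, this toggles exactly two consecutive edges among those crossed by $P_i$. So all patterns on these edges with an even number of open edges have the same conditional probability. There are at most $2^6$ such patterns.

The degree of $x$ is odd, so exactly one of $P_1,P_2$ crosses an even number of open edges. Therefore
$$\sum_{i=1}^2\mu(\text{all edges crossed by }P_i\text{ are closed}\mid\mathcal F_A)\ge2^{-6}.\tag{8}$$

*Step 3: the smaller domains.* Let $D_i$ be the set of vertices reachable from $0$ by lattice paths in $A$ that do not cross $P_i$. Then $v\notin D_i$. The edges crossed by $P_i$ have their endpoints within distance $3$ of $x$, so $D_i\supseteq\Lambda_{\rho-5}$.

Let $A_i$ be the complement of the component of $\mathbb Z^2\setminus D_i$ that contains $B\cup\{v\}$. It is a domain with $D_i\subseteq A_i\subseteq A\setminus\{v\}$. Every edge of $E(A)\cap\Delta A_i$ is crossed by $P_i$. So (8) gives (7).

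*Step 4: induction on $M$.* Let $A\supseteq\Lambda_{s+5M}$. On the event that $A$ has no leak, $\Lambda_s\not\leftrightarrow\infty$. This covers $M=0$.

For $M\ge1$, work on the $\mathcal F_A$-measurable event that $A$ has at most $M$ leaks, one of them at a given vertex $v\in A$. Apply (7) with $\rho=s+5M$. On $Z_i$, the domain $A_i$ has at most $M-1$ leaks. Also $\mathcal F_A\subseteq\mathcal F_{A_i}$ and $Z_i\in\mathcal F_{A_i}$. The induction hypothesis and the tower property give
$$\mu(\Lambda_s\not\leftrightarrow\infty\mid\mathcal F_A)\ge2^{-7(M-1)}\max_i\mu(Z_i\mid\mathcal F_A)\ge2^{-7M}.\qquad∎$$

The next lemma is stated as a remark in [KK, Section 4.3]. We include a proof.

**Lemma 13.** *The uniform odd subgraph almost surely has at most one infinite cluster.*

*Proof.* For $n\ge4$, define $F\subseteq E(\Lambda_n)$ as follows. Take the boundary cycles of the four squares $(\pm[1,n])\times(\pm[1,n])$. From each, delete one edge at its corner $(\pm n,\pm n)$. Then add the four two-edge paths $\{\pm2\}\times[-1,1]$ and $[-1,1]\times\{\pm2\}$. The graph $F$ is connected, and it contains every vertex of $\partial\Lambda_n$ except the four midpoints of the sides.

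The edges of $E(\Lambda_n)\setminus F$ connect all vertices of $\Lambda_n$. Indeed, they include both coordinate axes, and in the first quadrant they provide the following connections; the other quadrants are alike.

- The grid $[2,n-1]^2$ is intact, and is joined to every non-corner boundary vertex of $[1,n]^2$.
- The vertex $(3,1)$ and the corners $(1,1),(1,n),(n,1)$ are joined to the axes.
- The corner $(n,n)$ is attached by the deleted edge.

So $E(\Lambda_n)\setminus F$ contains a spanning tree of $\Lambda_n$. Given any configuration, add mod 2 the fundamental cycles, with respect to this tree, of the closed edges of $F$. This makes all of $F$ open, and the added set is an even subgraph of $\Lambda_n$. There are finitely many such subgraphs, and adding a fixed one preserves $\mu$. Hence this operation maps any event of positive probability onto an event of positive probability.

By ergodicity, the number $N$ of infinite clusters is almost surely constant. Suppose $N\ge2$. Choose $n$ so that, with probability greater than $15/16$, the box $\Lambda_n$ meets all infinite clusters (if $N<\infty$) or at least three of them (if $N=\infty$). The four edges leaving $\Lambda_n$ at the midpoints of its sides are all closed with probability $1/16$. So both events occur together with positive probability.

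Apply the operation on this event. Afterwards, all infinite components of $\omega\setminus E(\Lambda_n)$ that meet $\Lambda_n$ are joined through $F$. If $N<\infty$, the new configuration has exactly one infinite cluster, contradicting $N\ge2$. If $N=\infty$, it has a cluster with at least three ends, contradicting (BK2). ∎

*Proof of Theorem 3.* Suppose $\omega$ has an infinite cluster with positive probability. By ergodicity and Lemmas 12 and 13, Theorem 4 applies. So almost surely $\omega^*$ has no infinite cluster, and every box is surrounded by an open circuit.

We finish with the non-crossing observation of [KK]. Since $1-\omega$ has the same law as $\omega$, there is almost surely an infinite self-avoiding path of closed edges. Take an open circuit that strictly surrounds its first vertex. The path meets this circuit at a later vertex, which then has two closed edges and two open edges. That vertex has degree $2$ in $\omega$, which is impossible. ∎
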